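\documentclass[a4paper]{scrarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathbf{G}}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rk}{Remark}

\begin{document}
\title{Pure equilibrium states for gradient models and general spin models on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every nearest-neighbor model on a regular tree with a strictly positive transfer operator has a pure Gibbs measure which breaks no symmetry of the tree except its bipartition: every maximizer of the Bethe free energy is such a measure. This holds at all temperatures, for finite spin spaces and for $\Z$-valued gradient models with a summable transfer operator. For finite spin spaces these states, together with their entropy, can be approximated by local algorithms. It follows that the Bethe value is an asymptotic lower bound for the free energy of every such model on every locally tree-like sequence of bipartite regular graphs. Random graphs attain the bound, and gradient models on them select localized pure states. The proofs combine hypercontractivity with a continuity method.
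\end{abstract}

\noindent Keywords: Gibbs measure, gradient Gibbs measure, Bethe free energy, reconstruction, factor of i.i.d.

\section{Introduction}
On a regular tree, one invariant Hamiltonian can have a very large set of Gibbs measures. The low-temperature Ising ferromagnet already has uncountably many which are not invariant \cite[Theorem 12.31]{Ge11}. For integer-valued gradient models no temperature condition is needed. Henning and K\"ulske \cite{HK23} showed that every summable positive transfer operator admits gradient Gibbs measures which are not translation invariant. Homogeneous states are plentiful too: see \cite{HK21,AHKM24} at low temperature and \cite{AM26} at all temperatures.

Two questions arise from this abundance. Is there always a \emph{pure} state which keeps the symmetry of the tree? And which states describe the model on large finite graphs that look locally like the tree? The cavity method proposes the maximizers of the Bethe free energy and treats them as pure states, see \cite{DMS13} and the introduction of \cite{BDS}.

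What is known? Purity of a tree-indexed Markov chain is the reconstruction problem. There are sufficient criteria, such as the entropy bound of \cite{FK09}, which have to be checked model by model. For SOS-models, pure inhomogeneous states were constructed at low temperature in \cite{CKL23}. On arbitrary locally tree-like regular graphs the Bethe formula is known for special models, including the Ising and Potts ferromagnets \cite{DM10,DMSS14,BDS} and two-spin models on bipartite graphs \cite{SS14}. It is a lower bound on all graphs for log-supermodular models \cite{Ru12}, but not for all models on all bipartite graphs \cite{CRS22}.

The work closest to ours is that of Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV15}, see also \cite{GSVY16}. For finite spin spaces they expressed the Bethe value as an operator norm, and used this to determine the free energy and the dominant phases on \emph{random} regular graphs.

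\subsection{Main statement}
We make no assumption of monotonicity, convexity or low temperature. Informally our result reads as follows.

\medskip
\textit{In every model, the maximizers of the Bethe free energy are pure Gibbs measures of period at most two (Theorem \ref{thm:pure}). For finite spin spaces they can be built by local algorithms (Theorem \ref{thm:local}). Among all locally tree-like bipartite regular graphs, the random ones asymptotically minimize the free energy of every model, and the minimum is the Bethe value (Theorem \ref{thm:graphs}).}
\medskip

For positive semidefinite transfer operators the states are homogeneous and the graphs need not be bipartite. For gradient models, under the hypothesis of \cite{HK23}, we obtain localized pure states at all temperatures and show that random graphs select them. We also obtain non-invariant gradient states which are pure (Corollary \ref{cor:dob}).

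\subsection{Ideas of the proof}
\subsubsection*{From optimality to purity.}
On the tree of order $d$, a maximizer is an extremal pair for an $\ell^{(d+1)/d}\to\ell^{d+1}$ norm. Its transition kernel is therefore hypercontractive. By the duality between hypercontractivity and entropy inequalities \cite{AG76,CCE09}, each edge transmits at most a fraction $1/d$ of any information. This exactly balances the branching of the tree, and the case of equality can be excluded.

\subsubsection*{A path from independent spins to the optimal state.}
We mix the optimal edge law with the product of its marginals. Every chain on the resulting path is again hypercontractive. At each point of the path we maximize the free energy over all limits of local algorithms. A maximizer is a Gibbs measure, since otherwise local resampling would improve it; compare Shriver \cite{Sh23}. We want to show that it is the chain on the path.

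\subsubsection*{Isolation of the optimal state.}
The difficulty is that other invariant Gibbs measures may come arbitrarily close to this chain. We show that such a measure must contain a sparse set of defects with average degree strictly above two. Entropy inequalities of the kind found in \cite{Bo10,BSz18,Ra16} forbid this for limits of local algorithms. Hence the maximizer cannot leave the path.

\medskip
Section \ref{sec:def} fixes the setting. Section \ref{sec:pure} introduces the equilibrium states and states their purity. Section \ref{sec:graphs} contains the results on finite graphs and the steps leading to them. Section \ref{sec:app} treats examples. All proofs are in Section \ref{sec:proofs}.

\section{Definitions}\label{sec:def}
\subsection{Models on the Cayley tree}
Fix $d\ge2$ and put $p=(d+1)/d$, the exponent conjugate to $d+1$. The vertex set $V$ of the Cayley tree $\Gamma^d$ is the free product of $d+1$ groups of order two, with generators $a_1,\dots,a_{d+1}$. The edge $\{w,wa_i\}$ has \emph{color} $i$. \emph{Translations} are left multiplications, and words are \emph{even} or \emph{odd} according to their length. Let $o$ be the empty word, $o'=a_1$ and $b_i=\{o,a_i\}$. We write $B_r(x)$ for the ball of radius $r$, $B_r=B_r(o)$, and $B_r(\{x,y\})=B_r(x)\cup B_r(y)$.

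A measure is \emph{homogeneous} if it is invariant under all automorphisms. It is \emph{semi-homogeneous} if it is invariant under those which preserve parity.

We consider two kinds of models, with spin space $S$ and transfer operator $Q$.
\begin{itemize}
\item \emph{Finite models:} $S$ is finite and $Q:S\times S\to(0,\infty)$ is symmetric.
\item \emph{Gradient models:} $S=\Z$ and $Q(a,b)=Q(a-b)$, where $Q:\Z\to(0,\infty)$ is even and summable.
\end{itemize}
Gibbs measures are defined by the weight $\prod_{\{x,y\}}Q(\sigma_x,\sigma_y)$. A homogeneous external field can be absorbed into a finite $Q$. A Gibbs measure is \emph{pure} if it is tail trivial, equivalently extremal. In a gradient model, the increments of a Gibbs measure form a gradient Gibbs measure in the sense of \cite{HK23}.

We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy.

\subsection{Finite graphs and local rules}
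Finite graphs are $(d+1)$-regular and loopless, and may have multiple edges. Put
\[Z(G)=\sum_\sigma\prod_{\{x,y\}\in E(G)}Q(\sigma_x,\sigma_y).\]
In gradient models $G$ is required to be connected and one height is fixed to be $0$. We work in either of two settings.
\begin{itemize}
\item[(B)] $Q$ is arbitrary. The graphs are bipartite, with sides called even and odd.
\item[(P)] $Q$ is positive semidefinite. The graphs are arbitrary.
\end{itemize}
A sequence $(G_n)$ of such graphs is \emph{admissible} if, for every $r$, the fraction of vertices whose $r$-ball is not a tree tends to zero.

The random graph $\G_n$ has $2n$ vertices and is the union of $d+1$ independent uniform perfect matchings. In setting (B) these join two fixed sides of size $n$. It is standard that $\G_n$ is connected with probability tending to one and locally tree-like in probability \cite{Wo99}.

Following the matchings defines a vertex $vw$ for each vertex $v$ and word $w$. The \emph{empirical measure} of a configuration $\sigma$ on $\G_n$ is the law of $(\sigma_{vw})_{w\in V}$. Here $v$ is a uniform even vertex in (B) and a uniform vertex in (P). This measure is invariant under even translations.

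\begin{defn}
Give the vertices i.i.d.\ uniform labels. A \emph{local rule} $\A$ assigns to each vertex a spin which is a measurable function of the isomorphism class of its rooted labeled ball of some fixed radius. In setting (B) the rule may also use parity. Let $\nu^\A$ and $\rho^\A_G$ be the laws of the output on $\Gamma^d$ and on $G$. The \emph{entropy} of $\A$ is
\[h(\A)=\inf_{(G_n)\text{ admissible}}\ \liminf_{n\to\infty}\frac{H(\rho^\A_{G_n})}{|G_n|}.\]
\end{defn}
Thus $\nu^\A$ is a semi-homogeneous finite-range factor of i.i.d.

\section{Optimal boundary laws and pure states}\label{sec:pure}
\subsection{Equilibrium states}
Define
\[c=c(Q)=\sup\{\langle f,Qg\rangle: f,g\ge0,\ \|f\|_p=\|g\|_p=1\},\qquad \Phi=\frac{d+1}2\log c.\]
In gradient models $c\le\|Q\|_1$. A pair $(f,g)$ attaining the supremum is called \emph{optimal}. The number $\Phi$ is the maximal Bethe free energy, as in \cite{GSV15}; see \eqref{eq:bethe} below.

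\begin{lemma}\label{lem:opt}
Optimal pairs exist. In a gradient model, every maximizing sequence has a subsequence which converges in $\ell^p\times\ell^p$ after joint height shifts. Every optimal pair is strictly positive and satisfies
\begin{equation}\label{eq:bl}
Qg=c\,f^{1/d},\qquad Qf=c\,g^{1/d}.
\end{equation}
The probability vectors $f^p$ and $g^p$ have finite entropy. If $Q$ is positive semidefinite, then $f=g$.
\end{lemma}
Equation \eqref{eq:bl} is Zachary's boundary law equation \cite{Z83}. The compactness statement is an instance of concentration-compactness; see \cite{KS19,AM26} for closely related results.

Let $\pi$ be a strictly positive probability on $S\times S$ with marginals $m_0,m_1$, and put $K=\pi/(m_0\otimes m_1)$. Write $m_x$ for $m_0$ or $m_1$ according to the parity of $x$. The \emph{chain} with edge law $\pi$ is the semi-homogeneous measure whose marginal on each finite subtree $\Lambda$ is
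\begin{equation}\label{eq:chain}
\mu(\sigma_\Lambda)=\prod_{x\in\Lambda}m_x(\sigma_x)\prod_{\{x,y\}\subset\Lambda,\ x\text{ even}}K(\sigma_x,\sigma_y).
\end{equation}

\begin{defn}
The \emph{equilibrium state} of an optimal pair $(f,g)$ is the chain with edge law $\pi(a,b)=f(a)Q(a,b)g(b)/c$.
\end{defn}
By \eqref{eq:bl} we have $m_0=f^p$, $m_1=g^p$ and $K=Q/(c\,f^{1/d}\otimes g^{1/d})$. The factors $f,g$ in \eqref{eq:chain} cancel at every vertex of degree $d+1$ in $\Lambda$. So equilibrium states are Gibbs measures for $Q$.

\subsection{Hypercontractivity and purity}
Call a chain \emph{hypercontractive} if
\begin{equation}\label{eq:hc}
\pi(u\otimes v)\le\|u\|_{L^p(m_0)}\|v\|_{L^p(m_1)}\qquad\text{for all }u,v\ge0.
\end{equation}
Equilibrium states are hypercontractive, because $\pi(u\otimes v)=\langle fu,Q(gv)\rangle/c$.

\begin{lemma}\label{lem:hc}
Let $\pi$ satisfy \eqref{eq:hc}.
\begin{itemize}
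\item[i)] If $\pi'$ has marginals $m_0',m_1'$ and $D(\pi'\|\pi)<\infty$, then
\begin{equation}\label{eq:ent}
D(\pi'\|\pi)\ge\tfrac d{d+1}\bigl(D(m_0'\|m_0)+D(m_1'\|m_1)\bigr).
\end{equation}
\item[ii)] If $S$ is finite and $u,v$ are centered, then $|\pi(u\otimes v)|\le\frac1d\|u\|_{L^2(m_0)}\|v\|_{L^2(m_1)}$.
\item[iii)] For $0\le t<1$, the law $\pi_t=(1-t)\,m_0\otimes m_1+t\pi$ satisfies \eqref{eq:hc}. For this law, equality in \eqref{eq:ent} forces $\pi'=\pi_t$.
\end{itemize}
\end{lemma}
Part ii) is the linear stability of dominant phases, which was observed in \cite{GSV15}. The next theorem uses the full inequality \eqref{eq:ent}.

\begin{thm}\label{thm:pure}
A hypercontractive chain whose one-site marginals have finite entropy is tail trivial. Hence, in every finite model and every gradient model, all equilibrium states are pure. In particular a semi-homogeneous pure Gibbs measure always exists, and a homogeneous one exists if $Q$ is positive semidefinite.
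\end{thm}

\begin{rk}
Period two cannot be avoided. For the zero-field Ising antiferromagnet, the only homogeneous Markov chain Gibbs measure is the free state, and it is not pure at low temperature.
\end{rk}

Gluing two shifted copies of an equilibrium state along an edge gives the following analogue of Dobrushin states.
\begin{cor}\label{cor:dob}
Every gradient model has pure Gibbs measures $\mu^k$, $k\in\Z\setminus\{0\}$, whose gradient laws are pairwise distinct and not translation invariant.
\end{cor}

\section{Equilibrium states on finite graphs via a continuity method}\label{sec:graphs}
\subsection{Main results}
\begin{thm}\label{thm:local}
Let $\mu$ be an equilibrium state of a finite model, in setting (B) or (P). There are local rules $\A_k$ such that $\nu^{\A_k}\to\mu$ weakly and
\[h(\A_k)\longrightarrow\tfrac{d+1}2H(\pi)-\tfrac d2\bigl(H(m_0)+H(m_1)\bigr).\]
\end{thm}

\begin{thm}\label{thm:graphs}
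Consider a finite model or a gradient model, in setting (B) or (P).
\begin{itemize}
\item[i)] Every admissible sequence satisfies $\liminf_n|G_n|^{-1}\log Z(G_n)\ge\Phi$.
\item[ii)] $(2n)^{-1}\log Z(\G_n)\to\Phi$ in probability.
\item[iii)] Fix $r$ and $\varepsilon>0$, and sample $\sigma$ from the model on $\G_n$. With probability tending to one, the marginal on $B_r$ of its empirical measure is within $\varepsilon$, in total variation, of that of some equilibrium state. In gradient models this refers to the laws of the increments.
\end{itemize}
\end{thm}
For finite models, ii) is due to \cite{GSV15,GSVY16}, and iii) follows from ii) by the counting arguments of \cite{Bo10}. The new assertions are i), and all three parts for gradient models.

\begin{rk}
Some restriction on the graphs is necessary. Suppose that no optimal pair of a finite model has $f=g$. Then the proof of ii) bounds the free energy on non-bipartite random graphs by $\frac{d+1}2\log\max_{\|f\|_p=1}\langle f,Qf\rangle<\Phi$. We do not claim equality in i) for every sequence, nor that $\mu$ is itself a factor of i.i.d.
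\end{rk}

\subsection{Entropy bounds}
Let $A$ be a finite set and let $\nu$ be a measure on $A^V$ invariant under even translations. Following Bowen \cite{Bo10}, put
\[F_r(\nu)=\frac12\sum_{i=1}^{d+1}H(\nu_{B_r(b_i)})-\frac d2\bigl(H(\nu_{B_r(o)})+H(\nu_{B_r(o')})\bigr),\qquad F_{\le r}=\min_{0\le j\le r}F_j.\]
Let $\bar\nu$ be the tree-indexed Markov chain with the same edge marginals as $\nu$. The next two lemmas are versions of known facts \cite{Bo10,BSz18}, which we prove in the form needed here.

\begin{lemma}\label{lem:count}
\begin{itemize}
\item[i)] The expected number of $A$-valued configurations on $\G_n$ whose empirical measure agrees with $\nu$ on $B_{r+1}$ is at most $n^{O(1)}e^{2nF_{\le r}(\nu)}$, uniformly in $\nu$.
\item[ii)] $D(\nu_{B_r}\|\bar\nu_{B_r})\le4d^r\bigl(F_0(\nu)-F_{\le r}(\nu)\bigr)$.
\end{itemize}
\end{lemma}

For the rest of this section $S$ is finite. Let $\K$ be the closure of the set of pairs $(\nu^\A,h(\A))$, where $\A$ ranges over all local rules. This set is compact, and all measures occurring in it are semi-homogeneous.

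\begin{lemma}\label{lem:K}
Let $(\nu,h)\in\K$. Then $h\le F_r(\nu)$ for every $r$. Moreover $F_0(\tau_*\nu)\ge0$ for every measurable map $\tau:S^V\to\{0,1\}^V$ which commutes with even translations.
\end{lemma}

\subsection{Optimizing over local rules}
Fix an equilibrium state with edge law $\pi$. For $t\in[0,1]$ let $\mu_t$ be the chain with edge law $\pi_t$. Its one-site marginals do not depend on $t$, and its kernel is $K_t=1-t+tK$. Call a measure \emph{$t$-Gibbs} if it is Gibbs for the weight $\prod_xm_x(\sigma_x)\prod_{\{x,y\}}K_t(\sigma_x,\sigma_y)$. For a semi-homogeneous $\nu$, the mean logarithmic weight per site is
\[\E_t(\nu)=\tfrac12\,\nu\bigl(\log m_0(\sigma_o)+\log m_1(\sigma_{o'})\bigr)+\tfrac{d+1}2\,\nu\bigl(\log K_t(\sigma_o,\sigma_{o'})\bigr).\]
We will show that the continuous function
\[P(t)=\max_{(\nu,h)\in\K}\bigl(h+\E_t(\nu)\bigr)\]
vanishes identically.

\begin{lemma}\label{lem:gibbs}
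If $(\nu,h)\in\K$ attains $P(t)$, then $\nu$ is $t$-Gibbs.
\end{lemma}

\subsection{Isolation}
The following statement is the central step of the continuity method.
\begin{pro}\label{pro:iso}
Let $t_k\to t_0<1$ and $(\nu_k,h_k)\in\K$. Suppose that $\nu_k$ is $t_k$-Gibbs and that $\nu_k\to\mu_{t_0}$ weakly. Then $\nu_k=\mu_{t_k}$ for all large $k$.
\end{pro}

\section{Applications: SOS, discrete Gaussian and general models}\label{sec:app}
\subsection{A unique equilibrium state}
For the two standard gradient models the selection can be made complete. Write $\hat Q$ for the Fourier transform of $Q$.
\begin{thm}\label{thm:sos}
Consider a gradient model with $Q$ log-concave and $\hat Q>0$. The equilibrium state is unique up to a height shift. It is pure and homogeneous, and its one-site marginal is log-concave and symmetric about an integer. The empirical law of the increments on $\G_n$ converges in probability to its gradient law.
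\end{thm}
This covers all $\beta>0$ in the SOS-model $Q(j)=e^{-\beta|j|}$, where $\hat Q(k)=\sinh\beta/(\cosh\beta-\cos k)$. It also covers the discrete Gaussian $Q(j)=e^{-\beta j^2}$, where $\hat Q>0$ by Poisson summation.

\subsection{Heavy tails and finite models}
The inverse square model of \cite{HK23} has $Q(0)=1$ and $Q(j)=a/j^2$ otherwise. Theorem \ref{thm:pure}, Corollary \ref{cor:dob} and setting (B) of Theorem \ref{thm:graphs} apply for all $a>0$. Setting (P) applies for $a\le6/\pi^2$, since $\min\hat Q=1-a\pi^2/6$.

In the free state and in the height-periodic gradient states, the height difference along a long path is not tight \cite[Proposition 1]{HK23}. In a mixture of equilibrium states it is tight. So Theorem \ref{thm:graphs} shows that none of the former states describes the model on $\G_n$, at any temperature.

For a finite model, testing with constant $f$ and $g$ turns Theorem \ref{thm:graphs} i) into
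\[Z(G_n)\ge e^{-o(|G_n|)}\,|S|^{|G_n|}\Bigl(|S|^{-2}\sum_{a,b}Q(a,b)\Bigr)^{|E(G_n)|}.\]
For each fixed positive $Q$, this is Sidorenko's inequality \cite{Si93} up to a subexponential factor, along every admissible sequence.

\section{Proofs}\label{sec:proofs}
\subsection{Proofs for Section \ref{sec:pure}}
\begin{proof}[Proof of Lemma \ref{lem:opt}]
For finite $S$, existence is clear. Let $(f_k,g_k)$ be a maximizing sequence in a gradient model. Since $p<2$, we have $\sum_af_k(a)g_k(a+j)\le1$ for every $j$. As $Q$ is summable, there are $\delta>0$ and bounded $j_k$ for which this sum is at least $\delta$. By Cauchy--Schwarz, $\sum_a(f_k(a)g_k(a+j_k))^{p/2}\le1$. Hence
\[\max_a\bigl(f_k(a)g_k(a+j_k)\bigr)^{1-p/2}\ge\delta.\]
After joint shifts, a subsequence therefore has nonzero pointwise limits $f,g$.

Put $\alpha=\|f\|_p^p$ and $\beta=\|g\|_p^p$. The remainders $f_k-f$ and $g_k-g$ tend weakly to zero. By the Brezis--Lieb lemma, the $p$-th powers of their norms tend to $1-\alpha$ and $1-\beta$. The mixed terms in $\langle f_k,Qg_k\rangle$ vanish in the limit, so
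\[1\le(\alpha\beta)^{1/p}+\bigl((1-\alpha)(1-\beta)\bigr)^{1/p}\le\sqrt{\alpha\beta}+\sqrt{(1-\alpha)(1-\beta)}\le1.\]
Since $1/p>1/2$ and $\alpha\beta>0$, we get $\alpha=\beta=1$. Thus the convergence holds in norm and $(f,g)$ is optimal.

Equality in H\"older's inequality gives \eqref{eq:bl}, and hence strict positivity. In a gradient model $f^{1/d}=Qg/c\in\ell^p$. This means $\sum_a(f(a)^p)^{1/d}<\infty$, which implies finite entropy. The same holds for $g$. If $Q$ is positive semidefinite, then $c^2=\langle f,Qg\rangle^2\le\langle f,Qf\rangle\langle g,Qg\rangle$. So $(f,f)$ is optimal, and \eqref{eq:bl} gives $g=(Qf/c)^d=f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hc}]
i) The functions $u=(m_0'/m_0)^{1/p}$ and $v=(m_1'/m_1)^{1/p}$ have norm one. By Jensen's inequality,
\[\tfrac1p\bigl(D(m_0'\|m_0)+D(m_1'\|m_1)\bigr)-D(\pi'\|\pi)=\pi'\Bigl(\log\frac{(u\otimes v)\pi}{\pi'}\Bigr)\le\log\pi(u\otimes v)\le0.\]

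ii) Apply \eqref{eq:hc} to $1+\varepsilon u$ and $1\pm\varepsilon v$. The terms of order $\varepsilon^2$ give $|\pi(u\otimes v)|\le\frac{p-1}2(\|u\|_2^2+\|v\|_2^2)$. Now rescale $u,v$ and use $p-1=1/d$.

iii) We have $m_0(u)m_1(v)\le\|u\|_p\|v\|_p$. For nonzero $u,v\ge0$, equality holds only if both are constant. So $\pi_t$ satisfies \eqref{eq:hc}, and equality in the proof of i) forces $m_0'=m_0$ and $m_1'=m_1$. Then $D(\pi'\|\pi_t)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
Let $x,z$ be neighbors, and let $W$ be conditionally independent of $\sigma_x$ given $\sigma_z$. Apply \eqref{eq:ent} to the law of $(\sigma_x,\sigma_z)$ given $W$, and average. The left side becomes $I(\sigma_x,\sigma_z;W)=I(\sigma_z;W)$, which is finite. Rearranging gives
\begin{equation}\label{eq:sdpi}
I(\sigma_x;W)\le\tfrac1d\,I(\sigma_z;W).
\end{equation}

For an oriented edge $(x,y)$, let $W^r_{xy}$ be the spins at distance $r$ from $x$ on the side away from $y$. Put $\alpha_r^i=I(\sigma_x;W^r_{xy})$, where $i\in\{0,1\}$ is the parity of $x$. Let $z_1,\dots,z_d$ be the other neighbors of $x$. The variables $W_j=W^r_{z_jx}$ are i.i.d.\ given $\sigma_x$. By \eqref{eq:sdpi},
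\[\alpha^i_{r+1}=\sum_jI(\sigma_x;W_j)-\Bigl(\sum_jH(W_j)-H(W_1,\dots,W_d)\Bigr)\le\alpha_r^{1-i}-I(W_1;W_2).\]
Sum over $i$ and $r$. Since $\alpha_0^i=H(m_i)<\infty$, we obtain $I(W_1;W_2)\to0$ as $r\to\infty$, for both parities.

Fix $a\in S$ and put $Y_j=\mu(\sigma_x=a\mid W_j)$. Pinsker's inequality gives $\operatorname{Cov}(Y_1,Y_2)\to0$. On the other hand,
\[\operatorname{Cov}(Y_1,Y_2)=\operatorname{Var}\bigl(\mu(Y_1\mid\sigma_x)\bigr)\ge\operatorname{Cov}(Y_1,1_{\sigma_x=a})^2=\operatorname{Var}(Y_1)^2.\]
Hence $Y_1\to m_x(a)$ in $L^1$. Equivalently, the law of $W^r_{z_1x}$ given $\sigma_x=a$ is within $o(1)$ of its unconditional law in total variation.

Let $\Lambda$ be a finite subtree. Given $\sigma_\Lambda$, the variables $W^r_{zx}$ with $x\in\Lambda$, $z\notin\Lambda$ are independent, and the law of each depends only on $\sigma_x$. So this finite family is asymptotically independent of $\sigma_\Lambda$. By the Markov property, $\sigma_\Lambda$ is independent of the tail $\sigma$-algebra. As $\Lambda$ is arbitrary, the tail is trivial. The remaining assertions follow from Lemma \ref{lem:opt}.
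\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dob}]
Let $\mu$ be the equilibrium state of $(f,g)$. Deleting $\{o,o'\}$ splits $V$ into $V_0\ni o$ and $V_1\ni o'$. Let $\rho_k$ be the product of the marginals of $\mu$ on $V_0$ and $V_1$, with all heights in $V_1$ raised by $k$. It is tail trivial, being a product of two tail trivial measures. Let $\mu^k$ have density proportional to
\[Q(\sigma_o-\sigma_{o'})\,f(\sigma_o)^{-1/d}g(\sigma_{o'}-k)^{-1/d}\]
with respect to $\rho_k$. This function has integral $\langle f,Qg(\cdot-k)\rangle\le c$. The cancellation in \eqref{eq:chain} shows that $\mu^k$ is Gibbs. It is pure by absolute continuity.

Let $u,v$ be even vertices moving away from $o$ and from each other. By tail triviality, $(\sigma_u,\sigma_v)$ is asymptotically independent of $(\sigma_o,\sigma_{o'})$ under $\rho_k$. It therefore has the same limit law under $\mu^k$. Let $X,X'$ be independent with law $m_0$. Then $\sigma_v-\sigma_u$ converges in law to $X'-X+k$ if $u\in V_0$ and $v\in V_1$, and to $X'-X$ if $u,v\in V_0$. These laws are distinct for distinct $k$. Any pair $u,v$ can be moved arbitrarily deep into $V_0$ by an even translation, so the gradient law of $\mu^k$ is not invariant when $k\ne0$.
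\end{proof}

\subsection{Proofs for Section \ref{sec:graphs}}
\begin{proof}[Proof of Lemma \ref{lem:count}]
i) There are at most $e^{n(H(\nu_o)+H(\nu_{o'}))}$ configurations with the prescribed one-site frequencies. Fix one. By Stirling's formula, the $i$-th matching produces the pair frequencies $\nu_{b_i}$ with probability at most
\[n^{O(1)}e^{n(H(\nu_{b_i})-H(\nu_o)-H(\nu_{o'}))}.\]
This also holds in (P), because symmetrizing a pair law does not decrease its entropy. Multiplying gives the bound $n^{O(1)}e^{2nF_0(\nu)}$. For $j\le r$, apply this bound to the configuration $v\mapsto(\sigma_{vw})_{w\in B_j}$, which takes values in $A^{B_j}$ and determines $\sigma$. This gives the bound with $F_j$.

ii) For a finite subtree $\Lambda$ we have $H(\bar\nu_\Lambda)=\sum_xH(\sigma_x)-\sum_{\{x,y\}}I(\sigma_x;\sigma_y)$. Using $\frac{d+1}2|B_j(b_1)|-d|B_j|=1$, a count of vertices and edges shows $F_j(\bar\nu)=F_0(\nu)$. Moreover
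\[\Delta(\Lambda):=H(\bar\nu_\Lambda)-H(\nu_\Lambda)=D(\nu_\Lambda\|\bar\nu_\Lambda).\]
Let $v_j$ be the average of $\Delta(B_j(o))$ and $\Delta(B_j(o'))$, and let $e_j$ be the average of $\Delta(B_j(b_i))$ over $i$. With $\eta=F_0(\nu)-F_{\le r}(\nu)$ we have
\[\tfrac{d+1}2e_j-dv_j=F_0(\nu)-F_j(\nu)\le\eta\qquad(j\le r).\]
The balls $B_{j+1}(o)$ and $B_{j+1}(a_i)$ have union $B_{j+1}(b_i)$ and intersection $B_j(b_i)$. Submodularity of entropy, which is an equality for $\bar\nu$, gives $e_{j+1}+e_j\ge2v_{j+1}$. Adding the displayed inequalities for $j$ and $j+1$ yields $v_{j+1}\le dv_j+2\eta$. As $v_0=0$, we get $v_r\le2d^r\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:K}]
Consider first a local rule $\A$. Fix a finite alphabet and a radius. There are only polynomially many empirical marginals of that radius. By Lemma \ref{lem:count} i) and Markov's inequality, some admissible sequence of realizations of the bipartite random graph obeys all these counting bounds, up to polynomial factors. Bipartite graphs are allowed in both settings.

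The output of $\A$ has finite range of dependence. By Chebyshev's inequality, its empirical measure along this sequence tends to $\nu^\A$ in probability. So with probability $1-o(1)$ the output lies in a set of size at most $e^{2n(F_r(\nu^\A)+o(1))}$. This gives $h(\A)\le F_r(\nu^\A)$.

If $\tau$ has finite range, apply it to the output, using the edge colors. This produces at least one configuration with empirical measure close to $\tau_*\nu^\A$. Hence $F_0(\tau_*\nu^\A)\ge0$.

Both inequalities pass to the closure $\K$. For a measurable $\tau$, approximate $\tau_o$ and $\tau_{o'}$ in $\nu$-probability by local functions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gibbs}]
Let $\gamma_x$ be the single-site kernel of the $t$-model. The weights are strictly positive, so consistency with all $\gamma_x$ implies the Gibbs property \cite[Theorem 1.33]{Ge11}. Suppose $\nu$ is not $t$-Gibbs. By martingale convergence there are $r\ge1$ and $x\in\{o,o'\}$ with
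\[\kappa(\nu):=\nu\Bigl[D\bigl(\nu(\sigma_x\in\cdot\mid\sigma_{B_r(x)\setminus\{x\}})\,\big\|\,\gamma_x\bigr)\Bigr]>0.\]
The function $\kappa$ is weakly continuous.

Given a rule $\A$, define a rule $\A'$ as follows. Run $\A$. Using fresh labels, let $J$ be the set of vertices whose label is the smallest in their $r$-ball. Then resample each spin in $J$ from its kernel. Distinct vertices of $J$ are more than $r$ apart.

For a law $\rho$ on a finite graph, let $\mathcal F(\rho)$ be its entropy plus its expected logarithmic weight. For fixed $J$, resampling increases $\mathcal F$ by
\[\rho\Bigl[D\Bigl(\rho(\sigma_J\in\cdot\mid\sigma_{J^c})\,\Big\|\,\bigotimes_{v\in J}\gamma_v\Bigr)\Bigr]\ge\sum_{v\in J}\rho\Bigl[D\bigl(\rho(\sigma_v\in\cdot\mid\sigma_{B_r(v)\setminus\{v\}})\,\big\|\,\gamma_v\bigr)\Bigr].\]
Here we used superadditivity of relative entropy with respect to a product measure, and then convexity. The set $J$ is independent of the output of $\A$, and $\mathcal F$ is concave. So we may average over $J$. Along every admissible sequence, the expected logarithmic weight per site converges to its value on the tree. Therefore
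\[h(\A')+\E_t(\nu^{\A'})\ge h(\A)+\E_t(\nu^\A)+\frac{\kappa(\nu^\A)}{2|B_r|}.\]
Letting $(\nu^\A,h(\A))\to(\nu,h)$ contradicts maximality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:iso}]
Fix $\theta\in(t_0,1)$. Let $t\le\theta$, and let $(\nu,h)\in\K$ with $\nu$ a $t$-Gibbs measure. All constants below depend only on $\pi$, $d$ and $\theta$.

\emph{Step 1: the random boundary law.}
The \emph{children} of an oriented edge $(x,y)$ are the $d$ edges $(z,x)$ with $z\ne y$. For a function $\ell$ of $\sigma_z$, write $T\ell(a)=\mu_t(\ell(\sigma_z)\mid\sigma_x=a)$. Given a configuration $\sigma$, define
\begin{equation}\label{eq:rec}
\ell^0_{xy}=\frac{1_{\sigma_x}}{m_x},\qquad \ell^{r+1}_{xy}\propto\prod_{z\sim x,\ z\ne y}T\ell^r_{zx},\qquad m_x(\ell^{r+1}_{xy})=1.
\end{equation}
Each factor $T\ell^r_{zx}$ lies between two positive constants.

For $r\ge1$, let $\pi^r_{xy}$ be the conditional law under $\nu$ of the two spins on $\{x,y\}$, given the spins outside $B_{r-1}(\{x,y\})$. By the Gibbs property, its density with respect to $\pi_t$ is proportional to $\ell^r_{xy}\otimes\ell^r_{yx}$. These laws form a backwards martingale, so they converge almost surely to some $\pi^\infty_{xy}$. The two normalized factors are continuous functions of the law. Hence $\ell^r_{xy}\to\ell_{xy}$ almost surely. The limits solve the recursion in \eqref{eq:rec} and are equivariant measurable functions of $\sigma$. If all $\ell_{xy}$ equal $1$, then the conditional marginals on every finite subtree converge to those of $\mu_t$, and so $\nu=\mu_t$.

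\emph{Step 2: contraction in the absence of forks.}
Put $\delta_{xy}=\|\ell_{xy}-1\|_{L^2(m_x)}$, which is at most a constant $M$. The functions $w_z=T\ell_{zx}-1$ are centered. They satisfy $\|w_z\|_\infty\le C\delta_{zx}$ and, by Lemma \ref{lem:hc} ii), $\|w_z\|_2\le\frac td\delta_{zx}$. Write
\[\prod_z(1+w_z)=1+\sum_zw_z+R,\qquad\|R\|_\infty\le C\sum_{z\ne z'}\delta_{zx}\delta_{z'x}.\]
The normalizing constant $1+m_x(R)$ is bounded below. Thus, with a larger $C$,
\[\delta_{xy}\le\frac\theta d\sum_z\delta_{zx}+C\sum_{z\ne z'}\delta_{zx}\delta_{z'x}.\]

Choose $\varepsilon>0$ with $\theta':=\theta+Cd^2\varepsilon<1$. Call $(x,y)$ \emph{large} if $\delta_{xy}>\varepsilon$. A \emph{fork} is a large edge with at least two large children. Every edge with at most one large child satisfies
\begin{equation}\label{eq:contr}
\delta_{xy}\le\theta'\max_z\delta_{zx}.
\end{equation}
This has three consequences. First, every large edge has a large child. Second, fix $N$ with $(\theta')^NM<\varepsilon$; following large children from a large edge, one reaches a fork within $N$ steps. Third, if there is no large edge at all, then iterating \eqref{eq:contr} gives $\delta\equiv0$.

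\emph{Step 3: defects have average degree above two.}
Let $U$ be the set of vertices $x$ for which some $(x,y)$ is large. A large edge $(x,y)$ starts an infinite path in $U$ which leaves $x$ away from $y$. Let $U'\subset U$ be the union of all bi-infinite paths in $U$. Each vertex of $U'$ has at least two neighbors in $U'$.

Take $x\in U$. Within distance $N$ there is a fork $(x_1,y_1)$, with large children $(z,x_1)$ and $(z',x_1)$. Starting from $(z,x_1)$, we reach a second fork $(x_2,y_2)$ within $N$ steps. Three disjoint infinite paths in $U$ leave $x_2$. Two pass through large children of $(x_2,y_2)$, and the third returns to $x_1$ and continues through $z'$. So every vertex of $U$ is within distance $2N+1$ of a vertex of degree at least three in $U'$.

Let $u_0,u_1$ be the probabilities that $o\in U'$ and $o'\in U'$, and put $u=(u_0+u_1)/2$. Let $s$ be the probability that both lie in $U'$. A union bound shows that vertices of degree at least three in $U'$ have parity-averaged density at least $\eta u$, where $\eta=1/(2|B_{2N+1}|)$. Therefore
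\begin{equation}\label{eq:deg}
(d+1)s\ge(2+\eta)u.
\end{equation}
Also, $u=0$ implies that $U$ is empty almost surely, and hence that $\nu=\mu_t$.

\emph{Step 4: such defects cannot be sparse.}
Apply Lemma \ref{lem:K} to $\tau=1_{U'}$. For $0\le a\le2u$ we have $a\log(1/a)=a\log(1/u)+O(u)$. So for small $u>0$,
\[H(\tau_o,\tau_{o'})=(2u-s)\log\tfrac1u+O(u),\qquad H(\tau_o)+H(\tau_{o'})=2u\log\tfrac1u+O(u).\]
Together with \eqref{eq:deg} this gives
\[0\le F_0(\tau_*\nu)=\bigl(u-\tfrac{d+1}2s\bigr)\log\tfrac1u+O(u)\le-\tfrac\eta2u\log\tfrac1u+O(u).\]
This is impossible for small $u>0$. Thus there is a constant $u_*>0$ such that $u<u_*$ implies $\nu=\mu_t$.

\emph{Step 5: defects are sparse near $\mu_{t_0}$.}
By Step 1, there is a constant $\varepsilon'>0$ such that $\|\pi^\infty_{xy}-\pi_t\|_1\ge\varepsilon'$ whenever $(x,y)$ is large. By Markov's and Jensen's inequalities, for every $r\ge1$,
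\[u\le\frac{d+1}{\varepsilon'}\,\nu\|\pi^\infty_{oo'}-\pi_t\|_1\le\frac{d+1}{\varepsilon'}\,\nu\|\pi^r_{oo'}-\pi_t\|_1.\]
For fixed $r$, the last expression is jointly continuous in $(\nu,t)$, because $\pi^r_{oo'}$ is a local function of $\sigma$. The chain $\mu_{t_0}$ is tail trivial by Lemma \ref{lem:hc} iii) and Theorem \ref{thm:pure}. So we can choose $r$ for which the expression is below $u_*$ at $(\mu_{t_0},t_0)$. It is then below $u_*$ at $(\nu_k,t_k)$ for all large $k$, and Step 4 applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $(\nu,h)\in\K$, Lemmas \ref{lem:K} and \ref{lem:hc} give
\[h+\E_t(\nu)\le F_0(\nu)+\E_t(\nu)=-\tfrac{d+1}2D(\nu_{b_1}\|\pi_t)+\tfrac d2\bigl(D(\nu_o\|m_0)+D(\nu_{o'}\|m_1)\bigr)\le0.\]
Suppose the left side is zero and $t<1$. Then $\nu$ has edge law $\pi_t$ by Lemma \ref{lem:hc} iii). Also $F_0(\nu)=h\le F_r(\nu)$ for all $r$, so Lemma \ref{lem:count} ii) gives $\nu=\mu_t$.

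Sampling the spins independently from $m_0,m_1$ shows $P(0)=0$. Let $t_0$ be maximal such that $P=0$ on $[0,t_0]$, and suppose $t_0<1$. If $t_k\to t_0$ and $(\nu_k,h_k)$ attains $P(t_k)$, then every limit point attains $P(t_0)=0$. Hence $\nu_k\to\mu_{t_0}$. By Lemma \ref{lem:gibbs} and Proposition \ref{pro:iso}, $\nu_k=\mu_{t_k}$ for large $k$.

So there is an interval $[t_0,t_1]$ with $t_1>t_0$ on which $P(t)$ is attained at a pair $(\mu_t,h_t)$. For $s,t$ in this interval,
\[P(s)\ge h_t+\E_s(\mu_t)=P(t)-\tfrac{d+1}2D(\pi_t\|\pi_s)\ge P(t)-C|s-t|^2.\]
Exchanging $s$ and $t$ shows that $P$ has zero derivative on the interval. This contradicts the choice of $t_0$.

Thus $P\equiv0$, and $(\mu_t,F_0(\mu_t))\in\K$ for every $t<1$. Since $\K$ is closed, $(\mu,F_0(\mu))\in\K$. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs} for finite models]
Let $\nu$ be invariant under even translations. Put $f_\nu=\nu_o^{1/p}$, $g_\nu=\nu_{o'}^{1/p}$ and $\mathcal Q(\nu)=\frac12\sum_i\nu_{b_i}(\log Q)$. Let $\pi^\nu$ be the probability proportional to $f_\nu(a)Q(a,b)g_\nu(b)$. Expanding the relative entropies gives
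\begin{equation}\label{eq:bethe}
F_0(\nu)+\mathcal Q(\nu)=\tfrac{d+1}2\log\langle f_\nu,Qg_\nu\rangle-\tfrac12\sum_iD(\nu_{b_i}\|\pi^\nu)\le\Phi,
\end{equation}
with equality for equilibrium states.

i) Use the output of $\A_k$ from Theorem \ref{thm:local} in the Gibbs variational principle. This gives
\[\liminf_n|G_n|^{-1}\log Z(G_n)\ge h(\A_k)+\mathcal Q(\nu^{\A_k}),\]
and the right side tends to $F_0(\mu)+\mathcal Q(\mu)=\Phi$.

ii) A configuration on $\G_n$ with empirical measure $\nu$ has weight $e^{2n\mathcal Q(\nu)}$. By Lemma \ref{lem:count} i) and \eqref{eq:bethe}, the expectation of $Z(\G_n)$ is at most $n^{O(1)}e^{2n\Phi}$. Combine this with i).

iii) Suppose $F_{\le r}(\nu_k)+\mathcal Q(\nu_k)\to\Phi$. By \eqref{eq:bethe}, along a subsequence $(f_{\nu_k},g_{\nu_k})$ tends to an optimal pair, and all edge marginals tend to its edge law. Also $F_0(\nu_k)-F_{\le r}(\nu_k)\to0$. By Lemma \ref{lem:count} ii), $\nu_k$ tends on $B_r$ to the equilibrium state of this pair.

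Hence there is $\kappa>0$ such that $F_{\le r}(\nu)+\mathcal Q(\nu)\le\Phi-\kappa$ whenever $\nu$ is $\varepsilon$-far on $B_r$ from all equilibrium states. The configurations with such an empirical measure have expected total weight at most $n^{O(1)}e^{2n(\Phi-\kappa)}$. By ii), this is negligible compared with $Z(\G_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs} for gradient models]
i) Let $Q_N$ be the restriction of $Q$ to heights in $[-N,N]$, with partition function $Z_N$. Then $Z\ge Z_N/(2N+1)$ and $c(Q_N)\uparrow c$. If $Q$ is positive semidefinite, so is $Q_N$. Apply the finite case and let $N\to\infty$.

ii) We use the fuzzy operators $Q^q(a)=\sum_{j\equiv a\bmod q}Q(j)$ on $\Z_q$ from \cite{HK23}. On a connected graph, the pinned height configurations with a given reduction $\bar\sigma$ modulo $q$ have total weight at most $\prod_{\{x,y\}}Q^q(\bar\sigma_x-\bar\sigma_y)$.

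Let $f,g\ge0$ be unit vectors in $\ell^p(\Z_q)$. Cutting the cycle $\Z_q$ and extending by zero turns them into unit vectors $\tilde f,\tilde g$ on $\Z$. Consider the sum
\[\langle f,Q^qg\rangle=\sum_{j\in\Z}Q(j)\sum_{a\in\Z_q}f(a)g(a+j).\]
The term $(j,a)$ also occurs in $\langle\tilde f,Q\tilde g\rangle$ for all but a fraction $\min(1,|j|/q)$ of the cuts. The inner sums are at most one. So for some cut
\begin{equation}\label{eq:cut}
\langle f,Q^qg\rangle\le\langle\tilde f,Q\tilde g\rangle+\varepsilon_q,\qquad\varepsilon_q:=\sum_jQ(j)\min(1,|j|/q)\xrightarrow{q\to\infty}0.
\end{equation}
Thus $c(Q^q)\le c+\varepsilon_q$. The first moment bound for $Q^q$, followed by $q\to\infty$, gives the upper bound. This bound holds for both random graphs and any summable $Q$. The lower bound is i).

iii) We first control large increments. Let $Q'$ be $Q$ multiplied by $e$ on $\{|j|>M\}$. Then $c(Q')\le c+2\sum_{|j|>M}Q(j)$. The probability that more than a fraction $\eta$ of the edges carry an increment of size above $M$ is at most $e^{-\eta(d+1)n}Z_{Q'}(\G_n)/Z_Q(\G_n)$. By ii), this tends to zero in probability once $M$ is large.

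Represent increments modulo $q$ in $(-q/2,q/2]$. For $\eta$ small and $q>2M$, reduction modulo $q$ then changes the empirical law of the increments on $B_r$ by at most $\varepsilon/2$, with probability tending to one. As in the finite case, it now suffices to prove the following claim.

\emph{There are $q>2M$ and $\kappa>0$ such that, in the model $Q^q$, we have $F_{\le r}(\nu)+\mathcal Q(\nu)\le\Phi-\kappa$ whenever the increments of $\nu$ on $B_r$ are $\varepsilon/2$-far from those of all equilibrium states of $Q$.}

Otherwise there are $q_k\to\infty$ and such measures $\nu_k$ with $\liminf(F_{\le r}+\mathcal Q)(\nu_k)\ge\Phi$. Apply \eqref{eq:bethe} to $Q^{q_k}$ and cut the cycle as in \eqref{eq:cut}. The pairs $(\tilde f_{\nu_k},\tilde g_{\nu_k})$ form a maximizing sequence for $c$. Moreover the relative entropies in \eqref{eq:bethe} and the differences $(F_0-F_{\le r})(\nu_k)$ tend to zero.

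By Lemma \ref{lem:opt}, after shifts a subsequence of these pairs converges in $\ell^p$ to an optimal pair, with edge law $\pi$. Since $Q^{q_k}\ge Q$ and the normalizing constants tend to $c$, we have $\liminf\pi^{\nu_k}\ge\pi$ pointwise. So $\pi^{\nu_k}\to\pi$ in total variation, and the same holds for the edge marginals of $\nu_k$. The constant in Lemma \ref{lem:count} ii) does not depend on the alphabet. Hence $\nu_k$ converges on $B_r$, in total variation, to an equilibrium state, and so do the increments. This contradiction proves the claim.
\end{proof}

\subsection{Proofs for Section \ref{sec:app}}
\begin{proof}[Proof of Theorem \ref{thm:sos}]
Since $\hat Q$ is continuous and positive, $Q$ is positive definite and invertible on $\ell^2$. By Lemma \ref{lem:opt} every optimal pair has the form $(f,f)$, and we then call $f$ optimal.

\emph{Step 1: the ratio of two optimal vectors is monotone.}
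Put $\mathbf Q=Q\otimes Q$. For $F\ge0$ on $\Z^2$ let $R(a,\cdot)=QF(a,\cdot)$. The usual tensorization argument \cite{Be75} reads
\[\|\mathbf QF\|_{d+1}\le c\,\bigl\|\,\|R(a,b)\|_{\ell^p_a}\bigr\|_{\ell^{d+1}_b}\le c\,\bigl\|\,\|R(a,b)\|_{\ell^{d+1}_b}\bigr\|_{\ell^p_a}\le c^2\|F\|_p.\]
The middle step is Minkowski's inequality with exponent $d>1$. Equality therefore forces the rows of $R$ to be proportional. As $Q$ is injective, $F$ is then a product.

Let $f,g$ be optimal and $F=f\otimes g$, so that $\langle F,\mathbf QF\rangle=c^2$. Split $F=F_++F_-$ into its symmetric and antisymmetric parts, and put
\[F^\sharp(a,b)=F_+(a,b)+\operatorname{sgn}(a-b)|F_-(a,b)|.\]
This only exchanges some pairs of values of $F$, so $\|F^\sharp\|_p=1$. The two parts are orthogonal for the form $\mathbf Q$, and
\[\langle F_-,\mathbf QF_-\rangle=2\sum_{a>b,\ a'>b'}F_-(a,b)F_-(a',b')\bigl[Q(a-a')Q(b-b')-Q(a-b')Q(b-a')\bigr].\]
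The bracket is nonnegative by log-concavity. Hence $\langle F^\sharp,\mathbf QF^\sharp\rangle\ge c^2$, and $F^\sharp=u\otimes v$ is a product. By construction $u/v$ is nondecreasing, and $u\otimes v+v\otimes u=f\otimes g+g\otimes f$. A product of two linear forms determines its factors up to order and scalars. So $f/g$ is monotone.

Apply this to $f$ and its shift. A positive log-convex sequence cannot vanish at both ends, so $f$ is log-concave. In particular it decays exponentially.

\emph{Step 2: an optimal vector is symmetric about an integer.}
Let $y\in\ell^2$ be real and $\|u\|_p=1$. By Cauchy--Schwarz, $\langle u,y\rangle^2\le\langle u,Qu\rangle\langle y,Q^{-1}y\rangle$. Hence
\[\|y\|_{d+1}^2\le c\,\langle y,Q^{-1}y\rangle.\]
By \eqref{eq:bl}, both sides equal one at $x=f^{1/d}$. Define a real sequence $y$ by $\hat y=|\hat x|$. The right side is unchanged, so $\sum_ay(a)^{d+1}\le1=\sum_ax(a)^{d+1}$. In Fourier variables the last sum is the normalized integral of
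\[\hat x(k_1)\cdots\hat x(k_d)\,\overline{\hat x(k_1+\dots+k_d)},\]
and the first sum is the integral of its modulus. This continuous function is therefore nonnegative everywhere.

By Step 1, $\hat x$ is analytic and has finitely many zeros. Setting $k_3=\dots=k_d=0$ shows that $\chi=\hat x/|\hat x|$ satisfies $\chi(k+k')=\chi(k)\chi(k')$ almost everywhere. Integrating in $k'$ against a character not orthogonal to $\chi$ gives $\chi(k)=e^{ijk}$ for some $j\in\Z$. So a shift of $x$ has a real Fourier transform, and is even.

By Step 2, any two optimal vectors can be shifted to be even. Their ratio is then even and monotone, hence equal to one. The remaining assertions follow from Theorems \ref{thm:pure} and \ref{thm:graphs}.
\end{proof}

\end{document}
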